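\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Gb}{\mathbb{G}}
\newcommand{\Kb}{\mathbb{K}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Elliptic equations with prescribed singular set]{Semilinear local and nonlocal elliptic equations with source term and prescribed singular set}
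\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive weak-dual solutions of $\Lb u=u^p$ in a bounded $C^2$ domain with zero Dirichlet data. Here $\Lb$ is a local or nonlocal operator of order $2s$, described by two-sided bounds on its Green kernel. Solutions are known to be bounded when $p$ lies below a critical exponent $p^*$, which equals $\frac{N+1}{N-1}$ for the Laplacian. For the Laplacian and the restricted fractional Laplacian, we prove that if $p^*\le p<\frac{N+2s}{N-2s}$, then every nonempty closed subset of the boundary is the singular set of uncountably many solutions. This settles a conjecture of del Pino, Musso and Pacard, who treated the Laplacian for $p$ close to $p^*$. Using only the kernel bounds, we also construct unbounded solutions for every $p\ge p^*$, with a Cantor set of singularities and sharp two-sided estimates. In particular, $-\Delta u=u^p$ has positive very weak solutions, smooth inside the domain, for every Sobolev supercritical $p$, even in a ball.
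\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Solutions of a superlinear elliptic equation can be defined with very little regularity, by inverting the operator. One then asks whether every such solution is bounded and, if not, which sets can carry its singularities. We study these questions for positive solutions of
\begin{equation}\label{eq:E}
\Lb u=u^p\quad\text{in }\Omega,
\end{equation}
subject to
\begin{equation}\label{eq:D}
u=0\quad\text{on }\partial\Omega,\text{ and outside }\Omega\text{ when $\Lb$ requires exterior data}.
\end{equation}
The domain $\Omega\subset\R^N$, $N\ge2$, is bounded and of class $C^2$, and $p>1$. The operator $\Lb$ enters through its Green kernel, on which we place the assumptions of Subsection \ref{sub:ass}. The model cases are the Laplacian and the usual fractional Laplacians.

\medskip\noindent\textbf{Related works.}
For $\Lb=-\Delta$, the exponent $\frac{N+1}{N-1}$ goes back to the a priori estimates of Brezis and Turner \cite{BT}. Quittner and Souplet \cite{QS04} proved that very weak solutions are bounded below this exponent. Above it, Souplet \cite{So} found unbounded solutions of $-\Delta u=a(x)u^p$ for a suitable bounded coefficient $a\geq 0$. The pure power is harder, since there is no coefficient to absorb errors.

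The first solutions of \eqref{eq:E}--\eqref{eq:D} with boundary singularities in smooth domains are due to del Pino, Musso and Pacard \cite{DMP}. By a gluing method, they prescribed finitely many singular points, and also countable families, when $p$ equals or slightly exceeds $\frac{N+1}{N-1}$. They obtained singularities along $k$-dimensional submanifolds when $p$ equals or slightly exceeds $\frac{N-k+1}{N-k-1}$. They conjectured that solutions with isolated boundary singularities exist in the whole range
\begin{equation}\label{eq:range}
\frac{N+1}{N-1}\le p<\frac{N+2}{N-2};
\end{equation}
see also the introduction of \cite{BPV}. In the latter paper, Bidaut-V\'eron, Ponce and V\'eron determined the only possible singular behaviour in this range. As far as we know, existence has remained open away from the left endpoint.

More is known about interior singularities. Pacard \cite{Pa} prescribed an arbitrary closed singular set for $p=\frac N{N-2}$, and Chen and Lin \cite{CL} did so for a range of larger exponents. Mazzeo and Pacard \cite{MP} prescribed $k$-dimensional submanifolds for $\frac{N-k}{N-k-2}<p<\frac{N-k+2}{N-k-2}$. Cantor sets occur in Schoen's work \cite{Sc} on the conformal exponent, and submanifolds of the critical dimension in \cite{CD}. Fractional versions are given in \cite{ACGW,ACDFGW}. In dimension $N\ge3$, these constructions for the Laplacian need $p\le5$. For $p>5$ we know of no earlier positive very weak solution in a ball, where Pohozaev's identity excludes classical ones.

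Operators specified by their Green kernel, together with weak-dual solutions, were introduced and developed in \cite{BV,BFV,AGV}. In this framework, Huynh and Nguyen \cite{HN} studied $\Lb u=u^p+\lambda\mu$ with a measure $\mu$ and identified a critical exponent $p^*$. For $p<p^*$, small data are admissible and solutions are controlled by the potential of the datum. For $p\ge p^*$, they proved nonexistence by moving a normalized Dirac mass towards the boundary. For the Laplacian, see also \cite{BVV}.

\medskip\noindent\textbf{Purpose of the paper.}
We prove the conjecture of \cite{DMP}, extend it to arbitrary closed sets and to the fractional Laplacian, and construct unbounded solutions for all $p\ge p^*$. As in \cite{HN}, we add a datum to the equation and argue with the Green kernel. The new point is to use their obstruction as a source of solutions. We hold the total mass of source and datum fixed while the datum moves to the boundary. The obstruction forces the datum to vanish, so in the limit all the mass is carried by $u^p$.

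\section{Preliminaries, assumptions and examples}\label{sec:pre}

We write $\delta(x)=\dist(x,\partial\Omega)$, $d_\Omega=\operatorname{diam}\Omega$ and $p'=p/(p-1)$. The symbols $\lesssim$ and $\sim$ denote one-sided and two-sided inequalities up to constants, and $\wedge,\vee$ denote minimum and maximum. Let $\mathbf n_\xi$ be the inner unit normal at $\xi\in\partial\Omega$. We fix $r_0>0$ such that $\delta(\xi+t\mathbf n_\xi)=t$ for all $\xi\in\partial\Omega$ and $0\le t\le2r_0$.

\subsection{Function spaces}
Fix $s,\gamma\in(0,1]$. Let $L^q(\Omega,\delta^\gamma)$ be the Lebesgue space of the measure $\delta^\gamma dx$. We call
\[
\|g\|:=\int_\Omega|g|\,\delta^\gamma\,dx
\]
the \emph{mass} of $g$. The space $C_0(\Omega)$ consists of the continuous functions on $\overline\Omega$ that vanish on $\partial\Omega$, with the supremum norm.

\subsection{Assumptions}\label{sub:ass}
Set
\[
\sigma=N+2\gamma-2s,\qquad \alpha=\frac{2s}{p-1},\qquad p^*=\frac{N+\gamma}{N+\gamma-2s},\qquad p_S=\frac{N+2s}{N-2s},
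\]
with $p_S=\infty$ if $N=2s$. Note that $p\alpha=\alpha+2s=2sp'$, and that $p\ge p^*$ if and only if $p\alpha\le N+\gamma$.

We assume that $\Lb$ has a symmetric measurable Green kernel $G$, and put
\[
\Gb[g](x)=\int_\Omega G(x,y)g(y)\,dy,\qquad K(x,y)=\frac{G(x,y)}{\delta(x)^\gamma\delta(y)^\gamma},\qquad \Kb[g]=\frac{\Gb[g]}{\delta^\gamma}.
\]
Thus $\Kb[g](x)=\int_\Omega K(x,y)g(y)\delta(y)^\gamma dy$. Our basic assumption is the following.

\begin{enumerate}[label=(G\arabic*)]
\item There is $\theta$ with $0\vee(2\gamma-2s)<\theta<2\gamma$ such that
\[
\big(|x-y|+\delta(x)+\delta(y)\big)^{-\sigma}\lesssim K(x,y)\lesssim|x-y|^{-\sigma}\Big(1\wedge\frac{|x-y|}{\delta(x)\vee\delta(y)}\Big)^{\theta}.
\]
\end{enumerate}
It follows, for every $\theta$ in this interval, from the kernel hypothesis of \cite{HN}, which can be written as follows.
\begin{enumerate}[label=(G\arabic*),start=2]
\item $N>2s$ and $K(x,y)\sim|x-y|^{2s-N}\big(|x-y|+\delta(x)+\delta(y)\big)^{-2\gamma}$.
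\end{enumerate}
To prescribe the singular set we also need a quantitative Liouville property for the given exponent $p$.
\begin{enumerate}[label=(G\arabic*),start=3]
\item $G$ is continuous off the diagonal, and for each $M\ge1$ there are $R\ge2$ and $\eps_*\in(0,1)$ with the following property. Let $x_0\in\Omega$, $0<\ell\le\eps_*$, $B=\Omega\cap B(x_0,R\ell)$, $0\le f\in L^1(\Omega,\delta^\gamma)$ and $v=\Gb[f]$. If
\[
v\le M\ell^{-\alpha}\ \text{ and }\ f\le M\ell^{-p\alpha}\ \text{ in }B,\qquad \int_B|f-v^p|\,dx\le\eps_*\ell^{N-p\alpha},
\]
then $v(x_0)\le\frac12\ell^{-\alpha}$.
\end{enumerate}

\subsection{Examples}\label{sub:ex}\hfill

\textbf{The Laplacian.} Here $s=\gamma=1$. Assumption (G2) holds for $N\ge3$, while $G(x,y)\sim\log(1+\delta(x)\delta(y)|x-y|^{-2})$ for $N=2$; see \cite{CZ}. In the second case (G1) holds for every $\theta\in(0,2)$. Indeed, $\frac t{1+t}\le\log(1+t)\lesssim t\wedge t^{1-\theta/2}$, and $\delta(x)\sim\delta(y)$ when $2|x-y|\le\delta(x)\vee\delta(y)$.

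\textbf{The restricted fractional Laplacian.} For $(-\Delta)^s$, $0<s<1$, with zero exterior data, (G2) holds with $\gamma=s$ \cite{CS}. In Section \ref{sec:G3} we show that this operator and the Laplacian satisfy (G3) whenever $1<p<p_S$.

\textbf{Other operators.} Assumption (G2) holds for the spectral fractional Laplacian with $\gamma=1$, and for the censored fractional Laplacian with $s>\frac12$ and $\gamma=2s-1$. References and further examples are given in \cite{HN}.

\section{Formulation of the problem, features and main results}\label{sec:main}

\noindent\textbf{Formulation.}
\begin{definition}
A function $0\le u\in L^p(\Omega,\delta^\gamma)$ is a \emph{weak-dual solution} of \eqref{eq:E}--\eqref{eq:D} if
\[
\int_\Omega u\zeta\,dx=\int_\Omega u^p\,\Gb[\zeta]\,dx\qquad\text{for all }\zeta\in\delta^\gamma L^\infty(\Omega).
\]
Its \emph{singular set} $\Sing(u)$ consists of the points of $\overline\Omega$ in every neighbourhood of which $u$ is essentially unbounded.
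\end{definition}

By Fubini's theorem, the identity says that $u=\Gb[u^p]$ a.e., and we always use this representative. For the Laplacian these are the very weak solutions. That is, $u$ and $u^p\delta$ are integrable and $-\int u\Delta\varphi=\int u^p\varphi$ for all $\varphi\in C^2(\overline\Omega)$ vanishing on $\partial\Omega$.

\medskip\noindent\textbf{Features.} Three difficulties shape the proofs.
\begin{itemize}
\item The equation has no datum, and its minimal nonnegative solution is zero. Monotone iteration therefore gives nothing.
\item Away from $p^*$, an isolated singularity is not a small perturbation of a linear one. Gluing would require a singular model solution and an inverse of its linearization.
\item For $p\ge p_S$ the elliptic Liouville theorem fails, and with it the usual a priori bounds.
\end{itemize}

\medskip\noindent\textbf{Main results.}

\begin{theorem}[Prescribed singular set]\label{th:1}
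Let $p\ge p^*$, assume \textup{(G1)} and \textup{(G3)}, and let $S\subset\partial\Omega$ be nonempty and closed. Then for every sufficiently small $\eps>0$, problem \eqref{eq:E}--\eqref{eq:D} has a positive weak-dual solution $u$ with $\|u^p\|=\eps$, $\Sing(u)=S$ and
\begin{equation}\label{eq:up}
u\lesssim\dist(\cdot,S)^{-\alpha}\wedge\big(\delta^\gamma\dist(\cdot,S)^{-\sigma}\big)\quad\text{in }\Omega.
\end{equation}
In particular, this holds for $\Lb=(-\Delta)^s$ with $0<s\le1$ and $\frac{N+s}{N-s}\le p<p_S$.
\end{theorem}

\begin{corollary}[The conjecture of del Pino, Musso and Pacard]\label{cor:DMP}
Let $\Omega$ be smooth, let $p$ satisfy \eqref{eq:range}, and let $S\subset\partial\Omega$ be finite and nonempty. Then $-\Delta u=u^p$ has uncountably many positive very weak solutions $u\in C^2(\Omega)\cap C(\overline\Omega\setminus S)$ that vanish on $\partial\Omega\setminus S$ and tend to $+\infty$ nontangentially at each point of $S$.
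\end{corollary}

To prove Theorem \ref{th:1}, we place a datum near each point of a dense sequence in $S$. Its size is an unknown, determined by prescribing the mass in a small cell around the point. Leray--Schauder degree solves this problem, and (G3) supplies bounds that are uniform as the data approach the boundary. The prescribed masses are too large for a bounded solution, so every point remains singular in the limit. No model solution or nondegeneracy is needed. A different continuation argument was used in \cite{ACDFGW} to produce a radial singular solution.

Our second result has no upper restriction on $p$ and uses only the kernel bounds.

\begin{theorem}[All exponents above $p^*$]\label{th:2}
Assume one of the following.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textup{(G1)} holds, $p\ge p^*$ and $2sp'>1+\gamma$. Put $\gamma_0=\gamma$, and let $O$ be a nonempty relatively open subset of $\partial\Omega$.
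\item \textup{(G2)} holds and $p\ge\frac N{N-2s}$. Put $\gamma_0=0$, and let $O$ be a nonempty open subset of $\Omega$.
\end{enumerate}
Then there is a nonempty compact set $\Cc\subset O$ of Hausdorff dimension $d=N+\gamma_0-2sp'$ with the following property. For every sufficiently small $\eps>0$, problem \eqref{eq:E}--\eqref{eq:D} has a weak-dual solution $u$ with $\|u^p\|=\eps$, $\Sing(u)=\Cc$ and
\begin{equation}\label{eq:two}
u\sim\delta^\gamma\rho^{-\gamma_0-\alpha}\Big(\eps^{1-p}+\log\frac{2d_\Omega}{\rho}\Big)^{-\frac1{p-1}}\quad\text{in }\Omega\setminus\Cc,\qquad\text{where }\rho=\dist(\cdot,\Cc).
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:dich}
Under \textup{(G2)}, all weak-dual solutions of \eqref{eq:E}--\eqref{eq:D} are bounded if and only if $p<p^*$. For $\Lb=-\Delta$, $N\geq 2$ and every $p\ge\frac{N+1}{N-1}$, there are uncountably many unbounded positive very weak solutions in $C^\infty(\Omega)$.
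\end{corollary}

At the dimension $d$, the source term produces mass at a logarithmically slow rate across scales. This is the mechanism behind the logarithmic profiles of \cite{Av,DMP,BPV,CD}. Allowing non-integer $d$ makes it available for every $p$. We distribute the mass down the tree of the Cantor set and obtain an exact solution from Schauder's theorem.

\begin{remark}
The range in Corollary \ref{cor:DMP} cannot be extended at either end. Below it, solutions are bounded \cite{QS04}. At $p=\frac{N+2}{N-2}$, let $\Omega$ be a ball and $S$ a single point. The Kelvin transform about that point would give a positive classical solution in a half-space with zero boundary values, and there is none \cite{GS2}, \cite[Section 8]{QS19}. We make no claim about isolated singularities for $p>p_S$, and we do not verify (G3) for the spectral or censored operators.
\end{remark}

\noindent\textbf{Plan of the paper.} Section \ref{sec:green} collects the consequences of (G1). Theorems \ref{th:1} and \ref{th:2} are proved in Sections \ref{sec:pres} and \ref{sec:cantor}. Section \ref{sec:G3} verifies (G3) for $(-\Delta)^s$.

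\section{Green kernel}\label{sec:green}

In this section only (G1) is assumed. Put $\nu=\theta+2s-2\gamma\in(0,2s)$, so that $\theta-\sigma=\nu-N$ and $2\gamma-\theta=2s-\nu$.

\subsection{Basic estimates}

\begin{lemma}\label{lem:split}
There is $C_1$ such that for all $x\in\Omega$, $r>0$ and $g\ge0$,
\begin{align}
\int_{\Omega\cap B(x,r)}K(x,y)\delta(y)^{2\gamma}dy&\le C_1r^\nu(r+\delta(x))^{2s-\nu},\label{eq:near}\\
\Kb[g](x)&\le C_1r^{-\sigma}\|g\|+C_1r^\nu(r+\delta(x))^{2s-\nu}\esssup_{\Omega\cap B(x,r)}\frac g{\delta^\gamma}.\label{eq:split}
\end{align}
\end{lemma}

\begin{proof}
By (G1), $K(x,y)\delta(y)^{2\gamma}\lesssim|x-y|^{\nu-N}\delta(y)^{2s-\nu}$, and $\delta(y)\le r+\delta(x)$ in $B(x,r)$. This gives \eqref{eq:near}. Outside $B(x,r)$ we have $K(x,y)\lesssim r^{-\sigma}$, and \eqref{eq:split} follows.
\end{proof}

\begin{lemma}\label{lem:reg}
\textup{(i)} The operator $\Gb$ is compact on $L^2(\Omega)$. If $G$ is continuous off the diagonal, it is also compact from $L^\infty(\Omega)$ to $C_0(\Omega)$.

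\textup{(ii)} Let $0\le g\in L^1(\Omega,\delta^\gamma)$ and $u=\Gb[g]$. If $u$ is bounded and $g\lesssim u$ in $\Omega\cap B(\xi,r)$, then $u\lesssim\delta^\gamma$ in $\Omega\cap B(\xi,r/2)$.
\end{lemma}

\begin{proof}
By (G1), for $0\le t\le\theta$,
\begin{equation}\label{eq:Gt}
G(x,y)\lesssim\delta(x)^{\gamma-t}\delta(y)^{\gamma-\theta+t}|x-y|^{\nu-N}.
\end{equation}
The choice $t=\theta/2$ shows that $G$ is weakly singular and, off the diagonal, tends to zero at the boundary. This proves (i).

For $0\le b\le\gamma$, the choice $t=(\theta-\gamma-b)\vee0$ gives $\Gb[\delta^b]\lesssim\delta^{\gamma\wedge(b+2\gamma-\theta)}$. Suppose that $u\lesssim\delta^b$ in a ball $B(\xi,r')$ with $r'\le r$. In any smaller concentric ball, the part of $g$ outside $B(\xi,r')$ contributes at most $C\delta^\gamma$ to $u$. Hence $u\lesssim\delta^{\gamma\wedge(b+2\gamma-\theta)}$ there. Starting from $b=0$, we reach $b=\gamma$ in finitely many steps.
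\end{proof}

Our data are the following averaged versions of the normalized Dirac masses used in \cite{HN}. For $\xi\in\partial\Omega$ and $0<\tau\le r_0$, set
\[
\omega=B(\xi+\tau\mathbf n_\xi,\tau/2),\qquad \mu_{\xi,\tau}=\mathbf 1_\omega/\|\mathbf 1_\omega\|.
\]

\begin{lemma}\label{lem:datum}
There is $C_0$, independent of $\xi$ and $\tau$, such that $\mu_{\xi,\tau}\le C_0(|\cdot-\xi|+\tau)^{-2s}\,\Gb[\mu_{\xi,\tau}]$.
\end{lemma}

\begin{proof}
On $\omega$ we have $\delta\sim\tau\sim|\cdot-\xi|+\tau$. The lower bound in (G1) gives $\Gb[\mathbf 1_\omega]\gtrsim\tau^{2\gamma-\sigma+N}=\tau^{2s}$ there.
\end{proof}

\subsection{Concentration and limits}

The next result is a quantitative form of the supercritical nonexistence argument of \cite{HN}.

\begin{proposition}\label{prop:noconc}
Let $p\ge p^*$, $0\le g\in L^1(\Omega,\delta^\gamma)$ and $g\ge\Gb[g]^p$. Then, for $\xi\in\partial\Omega$ and $0<r<r_0$,
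\[
\|g\mathbf 1_{B(\xi,r)}\|^p\lesssim\frac{\|g\|}{\log(r_0/r)}.
\]
\end{proposition}

\begin{proof}
Put $m=\|g\mathbf 1_{B(\xi,r)}\|$. By (G1), $\Gb[g](x)\gtrsim m\,\delta(x)^\gamma|x-\xi|^{-\sigma}$ for $|x-\xi|\ge r$. We integrate the $p$-th power over an interior cone with vertex $\xi$, in which $\delta(x)\sim|x-\xi|$. This gives
\[
\|g\|\gtrsim m^p\int_r^{r_0}t^{N+\gamma(p+1)-p\sigma}\,\frac{dt}t.
\]
The exponent equals $-(p-1)(N+\gamma-p\alpha)\le0$, and the claim follows.
\end{proof}

\begin{proposition}\label{prop:limit}
Let $Z\subset\overline\Omega$ be a closed null set containing $\partial\Omega$. Let $g_n\ge0$ and $u_n=\Gb[g_n]$. Assume that
\begin{enumerate}[label=\textup{(\alph*)}]
\item on each compact subset of $\Omega\setminus Z$, for all large $n$, $g_n=u_n^p$ and $g_n$ is bounded uniformly in $n$;
\item $\lim_{r\to0}\limsup_{n\to\infty}\|g_n\mathbf 1_{\{\dist(\cdot,Z)<r\}}\|=0$.
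\end{enumerate}
Then, along a subsequence, $u_n\to u$ pointwise in $\Omega\setminus Z$ and $g_n\to u^p$ in $L^1(\Omega,\delta^\gamma)$, where $u$ is a weak-dual solution of \eqref{eq:E}--\eqref{eq:D}.
\end{proposition}

\begin{proof}
Along a subsequence, $g_n$ converges to some $g$ weakly-$*$ in $L^\infty$ on each compact subset of $\Omega\setminus Z$. By (b), $\|g\|<\infty$. Fix $x\in\Omega\setminus Z$. The function $G(x,\cdot)$ is integrable, and near $Z$ it is at most $C_x\delta^\gamma$. By (b), $u_n(x)\to u(x):=\Gb[g](x)$. By (a), $g_n\to u^p$ pointwise and boundedly on compact subsets of $\Omega\setminus Z$. Hence $g=u^p$, and (b) gives convergence in $L^1(\Omega,\delta^\gamma)$.
\end{proof}

\section{Semilinear equations: prescribed singular set}\label{sec:pres}

We now assume (G1), (G3) and $p\ge p^*$. Choose distinct points $\xi_j$, $j\in J$, that are dense in $S$, where $J=\{1,\dots,j_0\}$ or $J=\{1,2,\dots\}$.

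\subsection{Choice of parameters}
Let $R$ and $\eps_*$ be given by (G3) for $M=2^{p\alpha}+1$. Enlarging $R$, we may assume that $|B(0,R)|\ge1$. Put $\eps_1=\eps_*/(4|B(0,R)|)$. Fix $a>0$, and then $c_*\in(0,\frac12]$, so small that
\begin{equation}\label{eq:a}
Ra\le\tfrac12,\qquad 3d_\Omega a\le\eps_*,\qquad 2^{p\alpha}C_0a^{2s}\le\eps_1,\qquad |B(0,c_*/a)|\le\eps_*/2.
\end{equation}
Put $\Lambda=a^{-2s}+C_0$ and $b_1=2$. For $j\ge2$, put
\[
d_j=\min_{i<j}|\xi_j-\xi_i|,\qquad b_j=2+(4d_\Omega/d_j)^\sigma.
\]
For each $j$, choose $\kappa_j\in(0,\frac12]$ with
\begin{equation}\label{eq:kappa}
2^{4s+\sigma}C_1\Lambda b_j\kappa_j^\nu\le2^{-j-1}.
\end{equation}
Given radii $r_j$, we set
\[
B_j=B(\xi_j,r_j),\qquad m_j=2^{-j-1}(\kappa_jr_j)^\sigma/C_1.
\]
We take $r_1=2d_\Omega$, so that $\Omega\subset B_1$. For $j\ge2$ we take $r_j$ so small that
\begin{equation}\label{eq:r}
r_j\le2^{-j}c_*d_j,\qquad b_jr_j^\gamma\le1,\qquad (1+b_j)^p\int_{\Omega\cap B_j}\delta^{\gamma(p+1)}dx<m_j.
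\end{equation}
The last condition can be met because $N+\gamma(p+1)>\sigma$. Note that $r_j\le d_j/8$ for $j\ge2$ and that $\sum_jm_j<\infty$. Finally, fix $\eta_0\in(0,1]$ with
\begin{equation}\label{eq:eta}
4^sp\,d_\Omega^\gamma\,\eta_0\le\eps_1,\qquad \eta_0^{p-1}(1+b_1)^p\int_\Omega\delta^{\gamma(p+1)}dx<m_1.
\end{equation}

\subsection{A priori estimates}
Let $I$ be $J$ or a finite initial segment of $J$. In this subsection all indices range over $I$. Each point of $\Omega$ lies in only finitely many balls $B_j$, so the cells
\[
D_j=(\Omega\cap B_j)\setminus\bigcup_{k>j}B_k
\]
form a partition of $\Omega$. Given numbers $\tau_j\in[0,r_j]$, put
\[
\rho_j(x)=|x-\xi_j|+\tau_j,\qquad h_j=2^{-j}(r_j/\rho_j)^\sigma,\qquad H=1+\sum_jh_j.
\]
Outside $B_k$ we have $h_k\le2^{-k}$. In $B_j$ we have $\rho_i\ge d_j/2$ for $i<j$. Therefore
\begin{equation}\label{eq:H}
\sum_{i<j}h_i\le b_j-2\ \text{ in }B_j,\qquad H\le h_j+b_j\ \text{ in }D_j.
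\end{equation}

\begin{definition}
Let $0<\eta\le\eta_0$. A function $g\ge0$, with potential $u=\Gb[g]$, is \emph{admissible} for $(I,\eta,(\tau_j))$ if, for all $j$,
\begin{enumerate}[label=(A\arabic*)]
\item $\|g\mathbf 1_{D_j}\|=\eta m_j$;
\item $u\le(a\rho_j)^{-\alpha}$ in $D_j$;
\item $0\le g-u^p\le C_0\rho_j^{-2s}u$ a.e. in $D_j$;
\item $\sup_\Omega u/(\delta^\gamma H)<\infty$.
\end{enumerate}
\end{definition}

In the next three lemmas, $g$ is admissible and $g_j=g\mathbf 1_{D_j}$. By (A2) and (A3),
\begin{equation}\label{eq:lin}
g_j\le\Lambda\rho_j^{-2s}u.
\end{equation}

\begin{lemma}\label{lem:linear}
In $\Omega$ we have $u\le\eta\,\delta^\gamma H$ and $\Kb[g_j]\le\eta(h_j+2^{-j})$ for all $j$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the supremum in (A4). Fix $x\in\Omega$ and apply \eqref{eq:split} to $g_j$ with $r=\kappa_j\rho_j(x)$. We have $\delta(x)\le\rho_j(x)$, and $\rho_j\ge\rho_j(x)/2$ in $B(x,r)$. By (A1), \eqref{eq:lin}, \eqref{eq:H} and \eqref{eq:kappa},
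\[
\Kb[g_j](x)\le\frac\eta2h_j(x)+2^{4s}C_1\Lambda\kappa_j^\nu\,\Theta\big(2^\sigma h_j(x)+b_j\big)\le\frac\eta2h_j(x)+\frac\Theta2\big(h_j(x)+2^{-j}\big).
\]
Summing over $j$ gives $\Theta\le\frac12(\eta+\Theta)$. Since $\Theta$ is finite, $\Theta\le\eta$, and both claims follow.
\end{proof}

\begin{lemma}\label{lem:gain}
For every $j$ we have $u\le\frac34(a\rho_j)^{-\alpha}$ in $D_j$.
\end{lemma}

\begin{proof}
Fix $x_0\in D_j$. Put $\rho=\rho_j(x_0)$, $\ell=a\rho$ and $B=\Omega\cap B(x_0,R\ell)$. By \eqref{eq:a}, $\ell\le\eps_*<1$ and $B\subset B(x_0,\rho/2)$. We remove the later cells and apply (G3) to
\[
f=g\mathbf 1_{\Omega\setminus E}=\sum_{i\le j}g_i,\qquad v=\Gb[f],\qquad\text{where }E=\bigcup_{k>j}B_k.
\]

\textbf{Step 1. Estimates in $B\setminus E$.} Let $y\in B\setminus E$, so that $y\in D_i$ for some $i\le j$. We claim that $\rho_i(y)\ge\rho/2$. This is clear if $i=j$. If $i<j$, then $\rho\le2r_j$ and $|y-\xi_j|\le2r_j$, so $|y-\xi_i|\ge d_j-2r_j\ge\rho$. Thus (A2), (A3) and \eqref{eq:a} give
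\[
v\le u\le2^\alpha\ell^{-\alpha},\qquad 0\le f-u^p\le2^{p\alpha}C_0a^{2s}\ell^{-p\alpha}\le\eps_1\ell^{-p\alpha}\qquad\text{in }B\setminus E.
\]
Since $h_k\le2^{-k}$ outside $E$ for $k>j$, Lemma \ref{lem:linear} yields
\begin{equation}\label{eq:uv}
0\le u-v\le\eta\,\delta^\gamma\sum_{k>j}2^{1-k}\le\eta\,d_\Omega^\gamma\qquad\text{in }\Omega\setminus E.
\end{equation}
By \eqref{eq:eta}, it follows that $0\le u^p-v^p\le4^sp\,\ell^{-2s}\eta\,d_\Omega^\gamma\le\eps_1\ell^{-p\alpha}$ in $B\setminus E$. Hence $f\le M\ell^{-p\alpha}$ and $|f-v^p|\le2\eps_1\ell^{-p\alpha}$ there.

\textbf{Step 2. Estimates in $B\cap E$.} Here $f=0$. In $\Omega\cap B_k$ with $k>j$, Lemma \ref{lem:linear}, \eqref{eq:H} and \eqref{eq:r} give
\[
v\le\delta^\gamma\sum_{i\le j}(h_i+2^{-i})\le r_k^\gamma b_k\le1\le\ell^{-\alpha}.
\]
If $B_k$ meets $B$, then $d_k\le|\xi_k-\xi_j|\le r_k+\frac32\rho$. So $d_k\le2\rho$ and $r_k\le2^{1-k}c_*\rho$. Summing over $k\ge2$ and using \eqref{eq:a}, we get $|B\cap E|\le|B(0,c_*\rho)|\le\frac12\eps_*\ell^N$.

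\textbf{Step 3.} The two steps give $v\le M\ell^{-\alpha}$ and $f\le M\ell^{-p\alpha}$ in $B$, and
\[
\int_B|f-v^p|\,dx\le\big(2\eps_1|B(0,R)|+\tfrac12\eps_*\big)\ell^{N-p\alpha}=\eps_*\ell^{N-p\alpha}.
\]
By (G3), $v(x_0)\le\frac12\ell^{-\alpha}$. Since $\eta d_\Omega^\gamma\le\frac14\le\frac14\ell^{-\alpha}$, the claim follows from \eqref{eq:uv}.
\end{proof}

The third lemma says that a cell can hold its prescribed mass only with the help of a datum or a singularity.

\begin{lemma}\label{lem:nontriv}
If $\tau_j>0$, then $g>u^p$ on a subset of $D_j$ of positive measure.
\end{lemma}

\begin{proof}
Suppose that $g=u^p$ a.e. in $D_j$. Then (A1), (A3) and (A4) remain true when $\tau_j$ is replaced by any number in $(0,r_j]$. Put $c=(4/3)^{1/\alpha}>1$. By Lemma \ref{lem:gain}, $u\le(ac\rho_j)^{-\alpha}$ in $D_j$. So (A2) also remains true when $\tau_j$ is replaced by $(c\tau_j)\wedge r_j$.

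After finitely many such steps, $g$ is admissible with $\tau_j=r_j$. Then $h_j\le1$, and Lemma \ref{lem:linear} with \eqref{eq:H} gives $u\le\eta(1+b_j)\delta^\gamma$ in $D_j$. Hence
\[
\eta m_j=\int_{D_j}u^p\delta^\gamma dx\le\eta^p(1+b_j)^p\int_{\Omega\cap B_j}\delta^{\gamma(p+1)}dx<\eta m_j,
\]
where we used \eqref{eq:r} if $j\ge2$ and \eqref{eq:eta} if $j=1$. This is a contradiction.
\end{proof}

\subsection{The problem with data}
Let $I$ be finite. Since $\xi_j\notin\overline{B_k}$ for $k>j$, we have $\Omega\cap B(\xi_j,2\tau)\subset D_j$ for all $j\in I$ when $\tau$ is small. Fix such a $\tau\le r_0\wedge\min_{j\in I}r_j$. Take $\tau_j=\tau$ and $\mu_j=\mu_{\xi_j,\tau}$ for all $j\in I$. Then $\mu_j$ vanishes outside $D_j$.

\begin{proposition}\label{prop:degree}
For each $\eta\in(0,\eta_0]$ there is an admissible function of the form
\[
g=u^p+\sum_{j\in I}t_j\mu_j,\qquad u=\Gb[g],\qquad t_j>0.
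\]
\end{proposition}

\begin{proof}
For $\eta\in[0,\eta_0]$ and $v\in C_0(\Omega)$, define
\[
\lambda_j(\eta,v)=m_j-\eta^{p-1}\int_{D_j}|v|^p\delta^\gamma dx,\qquad T_\eta v=\Gb\Big[\eta^{p-1}|v|^p+\sum_j\lambda_j(\eta,v)\mu_j\Big].
\]
By Lemma \ref{lem:reg}(i), $(\eta,v)\mapsto T_\eta v$ is continuous and compact. The map $T_0$ is constant, with some value $v_0$. The function $H$ is bounded, so we can fix $M_1>\|v_0\|_\infty+d_\Omega^\gamma\sup H$. Let $\mathcal O$ be the set of $(\eta,v)\in[0,\eta_0]\times C_0(\Omega)$ such that
\[
\|v\|_\infty<M_1,\qquad \lambda_j(\eta,v)>0,\qquad \eta\sup_{D_j}(a\rho_j)^\alpha|v|<1\qquad(j\in I).
\]
This set is bounded and relatively open.

We show that every $(\eta,v)\in\overline{\mathcal O}$ with $v=T_\eta v$ lies in $\mathcal O$. This is clear for $\eta=0$, so let $\eta>0$. Since $\lambda_j\ge0$, we have $v\ge0$. Put $u=\eta v$ and $g=u^p+\eta\sum_j\lambda_j\mu_j$, so that $u=\Gb[g]$.

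Properties (A1) and (A2) hold by construction. Property (A3) follows from Lemma \ref{lem:datum} and $u\ge\eta\lambda_j\Gb[\mu_j]$. Since $u$ is bounded and $g\lesssim u$, Lemma \ref{lem:reg}(ii), applied in a large ball, gives (A4). So $g$ is admissible. Lemmas \ref{lem:linear}, \ref{lem:nontriv} and \ref{lem:gain} now give, in this order, the three strict inequalities that define $\mathcal O$.

By homotopy invariance, the Leray--Schauder degree of $\mathrm{Id}-T_\eta$ on the slice $\{v:(\eta,v)\in\mathcal O\}$ does not depend on $\eta$. At $\eta=0$ the slice is a ball containing $v_0$, and the degree is $1$. So $T_\eta$ has a fixed point in every slice.
\end{proof}

\begin{proof}[\sc Proof of Theorem \ref{th:1}]
Fix $\eta\in(0,\eta_0]$. Let $g_n$ and $u_n$ be given by Proposition \ref{prop:degree} for $I_n=\{j\in J:j\le n\}$ and some $\tau\le1/n$. Denote the corresponding cells by $D_j^n$, and the cells for $I=J$ by $D_j$. Then $D_j^n$ decreases to $D_j$.

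\textbf{Step 1. Passage to the limit.} We apply Proposition \ref{prop:limit} with $Z=\partial\Omega$. Condition (a) holds because $g_n=u_n^p$ on $\{\delta>2/n\}$ and $u_n\le(a\delta)^{-\alpha}$.

To check (b), let $\epsilon>0$ and choose $k$ with $\sum_{j>k}m_j<\epsilon$. By (A1), the cells $D_j^n$ with $j>k$ carry mass less than $\epsilon$. By Proposition \ref{prop:noconc}, there is $r>0$ such that the mass of $g_n$ in $\bigcup_{j\le k}B(\xi_j,r)$ is less than $\epsilon$ for all $n$. On the rest of $\Omega$, (A2) and \eqref{eq:lin} give $g_n\le\Lambda r^{-2s}(ar)^{-\alpha}$. This proves (b).

Along a subsequence, $u_n\to u$ pointwise and $g_n\to u^p$ in $L^1(\Omega,\delta^\gamma)$, where $u$ is a weak-dual solution. Properties (A1), (A2) and the bound of Lemma \ref{lem:linear} pass to the limit. Hence $u^p$ is admissible for $I=J$ with all $\tau_j=0$. It follows that $\|u^p\|=\eta\sum_jm_j$, which takes every small positive value as $\eta$ varies. It also follows that $u>0$ and that \eqref{eq:up} holds. In particular, $\Sing(u)\subset S$.

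\textbf{Step 2. Each $\xi_j$ is singular.} Suppose that $u$ is bounded near $\xi_j$. We claim that $u^p$ stays admissible when $\tau_j=0$ is replaced by a small $\tau_j>0$.

Properties (A1) and (A3) are unaffected. By Lemma \ref{lem:reg}(ii), $u\lesssim\delta^\gamma$ near $\xi_j$, so (A4) persists. By Lemma \ref{lem:gain}, $u\le(ac|x-\xi_j|)^{-\alpha}$ in $D_j$ with $c=(4/3)^{1/\alpha}$. This gives (A2) where $|x-\xi_j|\ge\tau_j/(c-1)$. At the remaining points, (A2) follows from the boundedness of $u$ once $\tau_j$ is small.

The claim contradicts Lemma \ref{lem:nontriv}. Thus the closed set $\Sing(u)$ contains every $\xi_j$, and it equals $S$. The last assertion of the theorem follows from Subsection \ref{sub:ex} and Proposition \ref{prop:G3}.
\end{proof}

\begin{proof}[\sc Proof of Corollary \ref{cor:DMP}]
By \eqref{eq:up} and interior regularity, the solutions of Theorem \ref{th:1} lie in $C^2(\Omega)\cap C(\overline\Omega\setminus S)$ and vanish on $\partial\Omega\setminus S$. They are unbounded near each point of $S$. Place such a point at the origin, with inner normal $e_N$.

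We use the classification of isolated boundary singularities in \cite{BPV}. In the range \eqref{eq:range}, a nonnegative solution that vanishes on the boundary near $0$, except at $0$, either extends continuously to $0$ or satisfies, as $x\to0$ with $x_N>0$,
\begin{align*}
|x|^{\frac2{p-1}}u(x)-\psi(x/|x|)&\to0&&\text{if }p>\tfrac{N+1}{N-1},\\
|x|^{N-1}\big(\log\tfrac1{|x|}\big)^{\frac{N-1}2}u(x)-c_N\,x_N/|x|&\to0&&\text{if }p=\tfrac{N+1}{N-1}.
\end{align*}
Here $c_N>0$, and $\psi$ is continuous and positive on the open upper half sphere. Continuous extension is excluded, so $u\to+\infty$ nontangentially.
\end{proof}

\section{Semilinear equations: all exponents above the critical one}\label{sec:cantor}

We treat both cases of Theorem \ref{th:2} together. Put $n_0=N-1$ in case (i) and $n_0=N$ in case (ii), and let $\sigma_0=N+2\gamma_0-2s$. The hypotheses say that $0\le d<n_0$. We shall use the identities
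\begin{equation}\label{eq:exp}
\sigma_0-d=\gamma_0+\alpha,\qquad N+\gamma_0(p+1)-p\sigma_0=-(p-1)d.
\end{equation}

\subsection{The Cantor set}
Fix a map $\Phi:[0,1]^{n_0}\to O$ with bi-Lipschitz constant $L$. If $d>0$, take a large integer $q$ and put $b=q^{n_0}$ and $\lambda=b^{-1/d}$. If $d=0$, take $q=b=1$ and a small $\lambda>0$. In both cases $b\lambda^d=1$, and $q\lambda$ is as small as we wish.

Divide the unit cube into $b$ equal cubes, keep in each the concentric cube of side $\lambda$, and iterate. We write $|Q|=k$ if the cube $Q$ belongs to generation $k$, and $Q'$ for any of its $b$ children. Let $\Cc$ be the image under $\Phi$ of the limit set. It has Hausdorff dimension $d$.

Put $\ell_k=4L\sqrt{n_0}\,\lambda^k$. For $|Q|=k\ge1$, let $B_Q$ be the ball of radius $\ell_k$ about the image of the centre of $Q$. For the unit cube, let $B_Q=\R^N$. When $q\lambda$ is small, the doubled balls $2B_{Q'}$ of the children of $Q$ are pairwise disjoint and contained in $\frac12B_Q$. The shells
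\[
W_Q=(\Omega\cap B_Q)\setminus\bigcup_{Q'}B_{Q'}
\]
partition $\Omega\setminus\Cc$. We take $q\lambda$ so small that, in addition, $\ell_1\le r_0$, the shell of the unit cube has positive measure, and in case (ii) the balls $2B_Q$ with $|Q|=1$ lie in a compact subset of $\Omega$. From now on constants may depend on $q$, $\lambda$ and $\Phi$.

For $|Q|=k$, we have $\rho\sim\ell_k$ and $\delta^\gamma\lesssim\ell_k^{\gamma_0}$ in $W_Q$. Moreover $W_Q$ contains a ball of radius $\sim\ell_k$ on which $\delta^\gamma\sim\ell_k^{\gamma_0}$. Hence
\begin{equation}\label{eq:omega}
\omega_Q:=\frac{\delta^{\gamma p}}{\int_{W_Q}\delta^{\gamma(p+1)}dx}\sim\ell_k^{-N-\gamma_0(p+1)}\delta^{\gamma p},\qquad\|\omega_Q\mathbf 1_{W_Q}\|=1.
\end{equation}

\begin{lemma}\label{lem:K}
Let $|Q|=k$ and $x\in W_Q$. Then
\begin{enumerate}[label=\textup{(\roman*)}]
\item $K(x,y)\gtrsim\ell_k^{-\sigma_0}$ for $y\in\Omega\cap B_Q$;
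\item $K(x,y)\lesssim\ell_j^{-\sigma_0}$ if $j\le k$ and $|x-y|\ge\ell_{j+1}/2$;
\item $\int_{\Omega\cap B(x,\ell_{k+1}/2)}K(x,y)\delta(y)^{\gamma(p+1)}dy\lesssim\ell_k^{2s+\gamma_0(p-1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $k=0$, or in case (i) of the theorem, these follow from (G1) and \eqref{eq:near}, because $\delta\lesssim\ell_k$ in $\Omega\cap2B_Q$. In case (ii) with $k\ge1$, we have $\delta(x)\sim1$. Then (G2) gives $K(x,y)\sim|x-y|^{2s-N}$ for all $y\in\Omega$, and the three estimates follow.
\end{proof}

\subsection{Distribution of the mass}
Fix $\vartheta\in(0,\frac12]$ with $1-\vartheta>\lambda^\alpha$. Let $\eps\in(0,1]$ and $n\ge1$. To each $v\in L^2(\Omega)$ we associate numbers $M_Q$, $|Q|\le n$, and a function $g=g[v]$, one generation at a time. For the unit cube, $M_Q=\eps$. If $|Q|<n$, set
\begin{equation}\label{eq:rule}
g=|v|^p\wedge(\vartheta M_Q\omega_Q)\ \text{ in }W_Q,\qquad M_{Q'}=\frac1b\big(M_Q-\|g\mathbf 1_{W_Q}\|\big).
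\end{equation}
If $|Q|=n$, set $g=M_Q\omega_Q$ in $W_Q$. Set $g=0$ elsewhere.

Put $m_Q=b^{|Q|}M_Q$. By construction,
\begin{equation}\label{eq:mass}
\|g\mathbf 1_{B_Q}\|=M_Q,\qquad g\le M_Q\omega_Q\ \text{ in }W_Q,\qquad (1-\vartheta)m_Q\le m_{Q'}\le m_Q\le\eps.
\end{equation}

\begin{lemma}\label{lem:pot}
If $|Q|=k<n$, then $\Kb[g]\sim M_Q\ell_k^{-\sigma_0}\sim m_Q\ell_k^{-\gamma_0-\alpha}$ in $W_Q$. The constants do not depend on $v$, $n$, $\eps$ or $Q$.
\end{lemma}

\begin{proof}
The second equivalence follows from $b^k\sim\ell_k^{-d}$ and \eqref{eq:exp}. The lower bound on $\Kb[g]$ follows from Lemma \ref{lem:K}(i) and \eqref{eq:mass}.

For the upper bound, fix $x\in W_Q$, and let $Q_0\supset\dots\supset Q_k=Q$ be the ancestors of $Q$. The ball $B(x,\ell_{k+1}/2)$ meets only the shells of $Q$, of its parent and of its children. By \eqref{eq:omega} and \eqref{eq:mass}, $g\lesssim M_Q\ell_k^{-N-\gamma_0(p+1)}\delta^{\gamma p}$ on these shells. By Lemma \ref{lem:K}(iii), this ball contributes at most $CM_Q\ell_k^{-\sigma_0}$ to $\Kb[g](x)$.

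Now let $|y-x|\ge\ell_{k+1}/2$, and let $j\le k$ be the largest index with $y\in B_{Q_j}$. If $j\le k-2$, then $x\in\frac12B_{Q_{j+1}}$ and $y\notin B_{Q_{j+1}}$, so $|x-y|\ge\ell_{j+1}/2$. If $j\ge k-1$, then $\ell_j\sim\ell_k$. In either case Lemma \ref{lem:K}(ii) gives $K(x,y)\lesssim\ell_j^{-\sigma_0}$. By \eqref{eq:mass}, these points contribute at most a constant times
\[
\sum_{j\le k}M_{Q_j}\ell_j^{-\sigma_0}\sim\sum_{j\le k}m_{Q_j}\ell_j^{-\gamma_0-\alpha}\le m_Q\ell_k^{-\gamma_0-\alpha}\sum_{j\le k}\Big(\frac{\lambda^{\alpha}}{1-\vartheta}\Big)^{k-j}.
\]
The last sum is bounded by the choice of $\vartheta$.
\end{proof}

\begin{proof}[\sc Proof of Theorem \ref{th:2}]
\textbf{Step 1. A fixed point.} For fixed $n$, the functions $g[v]$ are uniformly bounded. By dominated convergence, applied generation by generation, $v\mapsto g[v]$ is continuous on $L^2(\Omega)$. By Lemma \ref{lem:reg}(i) and Schauder's theorem, there is $u_n$ with $u_n=\Gb[g_n]$, where $g_n=g[u_n]$.

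\textbf{Step 2. The truncation is inactive.} Let $|Q|=k<n$. By Lemma \ref{lem:pot}, \eqref{eq:omega} and \eqref{eq:exp},
\begin{equation}\label{eq:cons}
u_n^p\sim M_Q^p\ell_k^{-p\sigma_0}\delta^{\gamma p}\sim M_Q^p\ell_k^{-(p-1)d}\omega_Q\sim m_Q^{p-1}M_Q\omega_Q\qquad\text{in }W_Q.
\end{equation}
Since $m_Q\le\eps$, we obtain $u_n^p\le\vartheta M_Q\omega_Q$ when $\eps$ is below a constant independent of $n$. We assume this from now on. Then \eqref{eq:rule} gives $g_n=u_n^p$ in $W_Q$.

\textbf{Step 3. Decay of the mass.} By \eqref{eq:rule} and \eqref{eq:cons}, $m_Q-m_{Q'}\sim m_Q^p$. Since $m_{Q'}\sim m_Q$, the mean value theorem gives $m_{Q'}^{1-p}-m_Q^{1-p}\sim1$. Hence
\begin{equation}\label{eq:mQ}
m_Q\sim(\eps^{1-p}+k)^{-\frac1{p-1}}\qquad\text{for }|Q|=k\le n.
\end{equation}

\textbf{Step 4. Passage to the limit.} Let $n>k$. By \eqref{eq:mQ}, the mass of $g_n$ in the $b^k$ balls of generation $k$ is at most $Ck^{-1/(p-1)}$. Outside these balls, $g_n=u_n^p$ is bounded uniformly in $n$. So Proposition \ref{prop:limit} applies with $Z=\partial\Omega\cup\Cc$. It gives a weak-dual solution $u$ with $\|u^p\|=\eps$.

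In $W_Q$ with $|Q|=k$, we have $\rho\sim\ell_k$ and $1+k\sim\log(2d_\Omega/\rho)$. Therefore Lemma \ref{lem:pot} and \eqref{eq:mQ} yield \eqref{eq:two}. This estimate shows that $u$ is bounded away from $\Cc$. It also shows that $u\to\infty$ at each point of $\Cc$, nontangentially in case (i). Thus $\Sing(u)=\Cc$.
\end{proof}

\begin{proof}[\sc Proof of Corollary \ref{cor:dich}]
Let $p\ge p^*$. If $2sp'>1+\gamma$, case (i) of Theorem \ref{th:2} applies. Otherwise $2sp'\le2\le N$, and case (ii) applies. For the Laplacian we are always in case (i). The solutions are then positive and locally bounded in $\Omega$, hence smooth there.

The range $p<p^*$ is known from \cite{HN}, and we recall the argument. By \cite[Section 4]{HN}, $\Gb$ maps $L^m(\Omega,\delta^\gamma)$ into $L^q(\Omega,\delta^\gamma)$ when $1\le m\le q\le\infty$ and $\frac1m-\frac1q<\frac{2s}{N+\gamma}$. Thus $u\in L^q(\Omega,\delta^\gamma)$ for all $q<p^*$. For $q$ close to $p^*$ we have $q>p$ and $\frac{p-1}q<\frac{2s}{N+\gamma}$. Each use of $u=\Gb[u^p]$ then lowers $1/q$ by a fixed amount, until $q=\infty$.
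\end{proof}

\section{Verification of the Liouville property}\label{sec:G3}

We use the following theorem. Let $0<s\le1$ and $1<p<p_S$, and let $U$ be $\R^N$ or an open half-space. If $V\ge0$ is bounded and continuous on $\R^N$, vanishes outside $U$, and solves $(-\Delta)^sV=V^p$ classically in $U$, then $V\equiv0$. For $s=1$ this is due to Gidas and Spruck \cite{GS1,GS2}; see also \cite[Section 8]{QS19}. For $s<1$, see \cite{CLL} and, for the half-space, also \cite{QX}.

The proof below follows the rescaling method of \cite{GS2}. Property (G3) plays the role that the doubling lemma plays in \cite{PQS}. The tail term arising for $s<1$ is of the kind studied in \cite{DJXY}.

\begin{proposition}\label{prop:G3}
The Laplacian and the restricted fractional Laplacian satisfy \textup{(G3)} for $1<p<p_S$.
\end{proposition}

\begin{proof}
Both Green kernels are continuous off the diagonal. Here $\gamma=s$, and we may take $\theta=\nu=s$. By \eqref{eq:Gt},
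\begin{equation}\label{eq:Gs}
G(x,y)\lesssim\delta(x)^s|x-y|^{s-N}.
\end{equation}
Let $f$, $v$, $x_0$, $\ell$ and $B$ be as in the hypotheses of (G3), with $\ell\le r_0$, and extend $v$ by zero. By \eqref{eq:Gs} and symmetry, $v\in L^1(\R^N)$. Moreover $(-\Delta)^sv=f$ in $\mathcal D'(\Omega)$.

\textbf{Step 1. Decay at the boundary.} Let $x\in\Omega\cap B(x_0,(R-1)\ell)$ with $\delta(x)\le\ell$. Choose $x'$ on the normal line through $x$ with $\delta(x')=\ell$ and $|x-x'|\le\ell$. If $|y-x|\ge\ell$, then $|x'-y|+\delta(x')+\delta(y)\le5|x-y|$, so $K(x,y)\lesssim K(x',y)$ by (G1). Using \eqref{eq:Gs} for $|y-x|<\ell$, we obtain
\begin{equation}\label{eq:bdry}
v(x)\lesssim\Big(\frac{\delta(x)}\ell\Big)^sv(x')+M\ell^{s-p\alpha}\delta(x)^s\lesssim M\Big(\frac{\delta(x)}\ell\Big)^s\ell^{-\alpha}.
\end{equation}

\textbf{Step 2. Rescaling.} Suppose that (G3) fails for some $M$. Then for each $n\ge2$ there is a counterexample with $R=n$ and $\eps_*=1/n$. Rescale it by setting
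\[
U_n=\ell^{-1}(\Omega-x_0),\qquad v_n(y)=\ell^\alpha v(x_0+\ell y),\qquad f_n(y)=\ell^{p\alpha}f(x_0+\ell y).
\]
Let $V_n=v_n\mathbf 1_{B(0,n)}$. Then $0\le V_n\le M$ and $V_n(0)>\frac12$. In $U_n\cap B(0,n)$ we have
\[
0\le f_n\le M,\qquad \|f_n-V_n^p\|_{L^1}\le1/n,\qquad (-\Delta)^sV_n=f_n+F_n.
\]
Here $F_n=0$ if $s=1$, while for $s<1$,
\[
F_n(y)=c_{N,s}\int_{|z|\ge n}\frac{v_n(z)}{|y-z|^{N+2s}}\,dz\ge0.
\]

We claim that $F_n\to0$ locally uniformly. Fix $r>0$. For large $n$ we have $\sup_{B(0,3r)}F_n\le2\inf_{B(0,3r)}F_n$. Since $\ell\le1/n$, the set $U_n\cap B(0,3r)$ contains a ball $B(z,r)$ for large $n$. Test the equation with $\varphi((\cdot-z)/r)$, where $0\le\varphi\in C_c^\infty(B(0,1))$ is fixed and nonzero. Since $f_n\ge0$ and $V_n\le M$, this gives $\inf_{B(0,3r)}F_n\lesssim Mr^{-2s}$. As $r$ is arbitrary, the claim follows.

\textbf{Step 3. The limit.} Along a subsequence, $U_n$ converges to a set $U$ that is $\R^N$ or a half-space. By interior H\"older estimates (see \cite{RS} for $s<1$) and \eqref{eq:bdry}, a further subsequence of $V_n$ converges locally uniformly in $\R^N$. The limit $V$ is continuous, satisfies $0\le V\le M$ and $V(0)\ge\frac12$, and vanishes outside $U$.

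By dominated convergence, $(-\Delta)^sV=V^p$ in $\mathcal D'(U)$. By interior regularity and the strong maximum principle, $V$ is positive and smooth in $U$. This contradicts the Liouville theorem stated above.
\end{proof}

\end{document}
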